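\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Mt}{\widetilde{\mathcal{M}}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\D}{\mathscr{D}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}

\title{The Fefferman--Stein inequality and $A_1$ weights\\ for the maximal function along the parabola}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\M$ be the maximal operator along the parabola and let $\Mt$ be the maximal operator of the adjoint averages. It is shown that
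\[
\int_{\R^2}(\M f)^p\,w\le C_p\int_{\R^2}|f|^p\,\Mt(\Mt w)
\]
for every weight $w$ and every $1<p<\infty$. The number of iterations is optimal: with $\Mt w$ on the right, the inequality fails for all such $p$. In particular, the condition $\Mt w\le Cw$ implies that $\M$ is bounded on $L^p(w)$. This condition does not self-improve, and it is not sufficient for the Hilbert transform along the parabola.
\end{abstract}

\section{Introduction and main results}

Let $\gamma(t)=(t,t^2)$. The maximal function along the parabola and its reflection are given, for Borel functions on $\R^2$, by
\[
\M f(x)=\sup_{r>0}\frac1{2r}\int_{-r}^r|f(x+\gamma(t))|\,dt,
\qquad
\Mt f(y)=\sup_{r>0}\frac1{2r}\int_{-r}^r|f(y-\gamma(t))|\,dt.
\]
A. Nagel, N. Rivi\`ere and S. Wainger \cite{NRW} proved that $\M$ is bounded on $L^p(\R^2)$ for $p>1$ (see also \cite{SW,DR}). We are concerned with its behavior with respect to an arbitrary weight, by which we mean a non-negative locally integrable Borel function.

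For the Hardy--Littlewood maximal operator $M$, C. Fefferman and E. M. Stein \cite{FS} showed that
\begin{equation}\label{eq:FS}
\int (Mf)^p\,w\le C_p\int|f|^p\,Mw,\qquad 1<p<\infty,
\end{equation}
for all weights $w$. It has since been a basic problem to find, for a given operator, the maximal function that controls it in this sense; see \cite{St79}. For Calder\'on--Zygmund operators, A. C\'ordoba and C. Fefferman \cite{CF} obtained the majorant $(Mw^r)^{1/r}$ with $r>1$. Later J. M. Wilson \cite{Wi} and C. P\'erez \cite{P} replaced the power by finitely many iterations of $M$, and the optimal number of iterations was found in \cite{P}. For the strong maximal function the question is raised in \cite[p.~472]{GR}. H. Saito and H. Tanaka \cite{ST} treated the planar strong and directional maximal operators, with a composition of two maximal operators acting on the weight.

Much less is known for averages over curves and surfaces. One approach interpolates, with change of measure, between weighted estimates and unweighted estimates coming from Fourier decay. It was developed for rough kernels in \cite{DR,Wa,Duo}. Another approach is sparse domination, obtained by M. T. Lacey \cite{La} for spherical maximal functions and by L. Cladek and Y. Ou \cite{CO} for Hilbert transforms along curves; see \cite{CDPV,Cen} for further developments. Both approaches impose conditions on a power $w^r$ with $r>1$. Sharp results are available for power weights and spherical means \cite{DV,FRS}. To our knowledge, it has been open whether $\M$ satisfies the analogue of \eqref{eq:FS} with $\Mt$, or with any iterate of $\Mt$, and even whether $\Mt w\le Cw$ implies that $\M$ is bounded on $L^p(w)$.

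In this paper we answer these questions. The majorant that we use is a maximal function over thickened arcs. For $r>0$ and $0<\varepsilon\le1/2$ let
\[
\Pi(r,\varepsilon)=\{z\in\R^2:\ |z_1|\le r,\ |z_2-z_1^2|\le\varepsilon z_1^2\},
\]
a set of area $\frac43\varepsilon r^3$. Writing $w(E)=\int_Ew$, we put
\[
\N w(y)=\sup_{r>0,\ 0<\varepsilon\le1/2}\frac{w\big(y-\Pi(r,\varepsilon)\big)}{\varepsilon r^3}.
\]

\begin{theorem}\label{thm:main}
Let $1<p<\infty$. For every weight $w$ and every Borel function $f$,
\begin{equation}\label{eq:main}
\int_{\R^2}(\M f)^p\,w\le C_p\int_{\R^2}|f|^p\,\N w\le 32\,C_p\int_{\R^2}|f|^p\,\Mt(\Mt w).
\end{equation}
\end{theorem}

The second iteration cannot be removed. The literal analogue of \eqref{eq:FS} is false, even as a restricted weak type inequality and for large $p$.

\begin{theorem}\label{thm:one}
There is an absolute constant $C$ with the following property. For every integer $N\ge64$ there are a bounded, compactly supported weight $w$ and a bounded Borel set $E$ such that
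\[
w\big(\{\M\chi_E>1/40\}\big)\ge \frac N{40},\qquad \int_E\Mt w\le CN^{2/3}.
\]
Hence the inequality $\int(\M f)^pw\le C_p\int|f|^p\,\Mt w$ fails for every $1\le p<\infty$.
\end{theorem}

We say that $w\in A_1(\gamma)$ if $\Mt w\le Aw$ almost everywhere for some constant $A$, and we write $[w]_{A_1(\gamma)}$ for the least such constant. For these weights the number of iterations only affects the size of the bound.

\begin{corollary}\label{cor:A1}
If $w\in A_1(\gamma)$ and $1<p<\infty$, then
\[
\|\M f\|_{L^p(w)}\le C_p\,[w]_{A_1(\gamma)}^{2/p}\,\|f\|_{L^p(w)}.
\]
\end{corollary}

The class $A_1(\gamma)$ differs from the classical $A_1$ class in two respects. It does not self-improve, so Corollary \ref{cor:A1} cannot be reached by passing through $w^{1+\delta}$. Moreover, it is not sufficient for the associated singular integral
\[
\mathcal Hf(x)=\mathrm{p.v.}\int_{\R}f(x+\gamma(t))\,\frac{dt}t.
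\]

\begin{proposition}\label{prop:H}
There is a bounded positive weight $u\in A_1(\gamma)$ such that, for every $1<p<\infty$ and every $\delta>0$, the operator $\mathcal H$ is unbounded on $L^p(u)$ and $\M$ is unbounded on $L^p(u^{1+\delta})$.
\end{proposition}

Theorem \ref{thm:main} rests on a covering lemma for weighted families of arcs, in the spirit of C\'ordoba and R. Fefferman \cite{CRF}. Arcs of length $2^k$ have slope comparable to $2^k$. Thus the densities produced by arcs of different lengths have their high frequencies in different lacunary sectors, and the sectorial Littlewood--Paley theory of Nagel, Stein and Wainger \cite{NSW} applies. The difficulty is that these densities are controlled only where $\N w$ is small, and an ordinary truncation destroys the frequency localization. We realize each density as the real part of a holomorphic function $F$ of two variables, and we truncate by passing to $F/(1+F)$. Holomorphic cut-offs are a classical tool in one variable; see for instance \cite{Bo}. A count of the crossings between arcs then lets us sum over all heights of truncation.

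Section \ref{sec:pre} contains the notation and the linearization of $\M$. The covering lemma and the construction behind Theorem \ref{thm:one} occupy Section \ref{sec:lem}. The results stated above are deduced in Section \ref{sec:proofs}.

\section{Preliminaries and notation}\label{sec:pre}

The letters $C$ and $c$ denote positive constants that depend only on their subscripts. For an interval or rectangle $Q$, we write $c_Q$ for its center and $aQ$ for its closed concentric dilate by the factor $a$. Let $\D_k$ be the family of rectangles $I\times I'$, where $I$ and $I'$ are dyadic intervals of lengths $2^k$ and $4^k$. The sets
\[
B(x,r)=x+(-r,r)\times(-r^2,r^2)
\]
are the balls of the metric $\max\{|x_1-x_1'|,|x_2-x_2'|^{1/2}\}$.

From now on $M$ is the uncentered maximal operator on the line, so that $|\{M\mu>t\}|\le2\|\mu\|/t$ for finite positive measures $\mu$. In the plane, $M_1$ is the Hardy--Littlewood operator in the first variable and $M_S$ is the strong maximal operator. Both are bounded on $L^q(\R^2)$ for $q>1$.

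\subsection{Thickened arcs}

\begin{lemma}\label{lem:N}
For every weight $w$ we have $\N w\le32\,\Mt(\Mt w)$.
\end{lemma}

\begin{proof}
Let $z\in\Pi(r,\varepsilon)$. Since $2z_2\ge z_1^2$, we can write $z=\gamma(s)+\gamma(t)$ with real $s,t$ and $|s|\le|t|$. Then $|z_1|\le2|t|$ and
\[
2|s||t|=|z_2-z_1^2|\le\varepsilon z_1^2\le2\varepsilon r|t|.
\]
Thus $|s|\le\varepsilon r$ and $|t|\le2r$, and the Jacobian $2|t-s|$ is at most $2(|z_1|+2|s|)\le4r$. It follows that
\[
w\big(y-\Pi(r,\varepsilon)\big)\le4r\int_{-\varepsilon r}^{\varepsilon r}\int_{-2r}^{2r}w(y-\gamma(s)-\gamma(t))\,dt\,ds\le32\,\varepsilon r^3\,\Mt(\Mt w)(y).\qedhere
\]
\end{proof}

\subsection{Selections of arcs}\label{sub:sel}

The parabola with vertex $x$ is the set of points $y$ at which
\[
\phi(x,y):=y_2-x_2-(y_1-x_1)^2
\]
vanishes. A dyadic interval $I=[a,a+2^k)$ is \emph{adapted to $x$} if $2\cdot2^k\le a-x_1<5\cdot2^k$. In that case
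\begin{equation}\label{eq:adapt}
2\le\frac{s-x_1}{2^k}\le6\quad(s\in I),\qquad 1\le\frac{s-x_1}{2^k}\le7\quad(s\in3I),
\end{equation}
and we put
\[
A_If(x)=\frac1{|I|}\int_If\big(s,x_2+(s-x_1)^2\big)\,ds.
\]
A \emph{selection} consists of a bounded Borel set $X\subset\R^2$ and a Borel map $x\mapsto I(x)$ on $X$, with finitely many values, such that $I(x)$ is adapted to $x$ and $|I(x)|=2^{k(x)}$ with $k(x)\in10\Z$.

Until the end of Subsection \ref{sub:cover} we fix a selection and a bounded weight $w$, and \emph{the indices $j,k,l$ range over $10\Z$}. For $j<k$ and $y\in\R^2$ let
\[
X_{k,j}(y)=\{x\in X:\ k(x)=k,\ y_1\in I(x),\ |\phi(x,y)|\le32\cdot2^{k+j}\}.
\]
These are the vertices of the arcs of scale $2^k$ that pass within horizontal distance about $2^j$ of $y$. Since $j\le k-10$, we have $32\cdot2^{k+j}\le4^k/32$. For a Borel set $Y\subset X$ define
\[
g^Y_{k,j}(y)=2^{-2k-j}\,w\big(Y\cap X_{k,j}(y)\big),\qquad g_{k,j}=g^X_{k,j},
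\]
and put
\[
G_j=\sum_{k>j}g_{k,j},\qquad G=\sup_jG_j.
\]
Finally, let
\[
W=2000\,\N w,\qquad \kappa(x)=8^{-k(x)}\,w\big(B(x,2^{k(x)}/100)\big).
\]

\begin{lemma}\label{lem:basic}
The following statements hold.
\begin{enumerate}
\item[(a)] $\int_XA_{I(x)}f(x)\,w(x)\,dx\le\int fG$ for all $f\ge0$.
\item[(b)] $g_{k,j}(y)\le W(y)$ for all $j<k$ and all $y$.
\item[(c)] $\kappa(x)\le W(y)$ whenever $x\in X_{k,j}(y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $X_k=\{x\in X:k(x)=k\}$. The left side equals $\sum_k\int fg_k$, where
\[
g_k(y)=2^{-k}\int_{\R}(w\chi_{X_k})(y-\gamma(t))\,\chi_{I(y-\gamma(t))}(y_1)\,dt.
\]
The substitution $x=(y_1-t,\,y_2+h-t^2)$ has Jacobian one, and it gives
\[
g_{k,j}(y)=2^{-k-j}\int_{|h|\le32\cdot2^{k+j}}g_k(y_1,y_2+h)\,dh.
\]
By Lebesgue differentiation, $g_{k,j}\to64g_k$ almost everywhere as $j\to-\infty$. Only finitely many $k$ occur, so $\sum_kg_k\le G$ almost everywhere.

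(b) By \eqref{eq:adapt}, $X_{k,j}(y)\subset y-\Pi(6\cdot2^k,\,8\cdot2^{j-k})$. Hence $g_{k,j}\le8\cdot6^3\,\N w\le W$.

(c) If $x'\in B(x,2^k/100)$, then $2^k\le y_1-x_1'\le7\cdot2^k$ and
\[
|\phi(x',y)|\le\Big(\frac1{32}+\frac1{10^4}+\frac{13}{100}\Big)4^k\le\frac12(y_1-x_1')^2.
\]
So this ball lies in $y-\Pi(7\cdot2^k,1/2)$, and $\kappa(x)\le\frac127^3\,\N w(y)\le W(y)$.
\end{proof}

\subsection{Lacunary sectors}\label{sub:LP}

We use the normalization $\widehat h(\xi)=\int h(y)e^{-iy\cdot\xi}\,dy$. Fix a smooth function $\psi$ supported in $[1/4,32]$ and equal to $1$ on $[1/2,16]$. Fix also a smooth function $\vartheta$ on $\R^2$ that equals $0$ for $|\xi|\le1$ and $1$ for $|\xi|\ge2$. Let
\[
m(\xi)=\psi(-\xi_1/\xi_2)\,\vartheta(\xi),\qquad m_k(\xi)=m(2^k\xi_1,4^k\xi_2),\qquad \widehat{S_kh}=m_k\widehat h,
\]
with $m=0$ on $\{\xi_2=0\}$. Then $m$ is smooth and $|\partial^\beta m(\xi)|\le C_\beta(1+|\xi|)^{-|\beta|}$.

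The functions $m_k$, $k\in10\Z$, have disjoint supports and satisfy $|\xi^\beta\partial^\beta m_k(\xi)|\le C_\beta$. By the Marcinkiewicz multiplier theorem \cite[Chapter IV, \S6]{St70}, the finite sums $\sum\pm S_k$ are uniformly bounded on $L^q(\R^2)$ for $1<q<\infty$. Khintchine's inequality and duality then give
\begin{equation}\label{eq:LP}
\Big\|\sum_kS_kh_k\Big\|_q\le C_q\Big\|\Big(\sum_k|h_k|^2\Big)^{1/2}\Big\|_q,\qquad1<q<\infty.
\end{equation}

\section{Lemmata}\label{sec:lem}

Our goal is to show that $G$ is rarely much larger than $W$. For a Borel set $Y\subset X$ and $t,K>0$, let $\Omega(Y,t,K)$ be the set of points $y$ for which there is an index $j$ such that
\begin{equation}\label{eq:Omega}
g_{k,j}(y)\le t\quad\text{for all }k>j,\qquad\text{and}\qquad\sum_{k>j}g^Y_{k,j}(y)>Kt.
\end{equation}
We estimate the measure of this set in two ways, in Lemmas \ref{lem:light} and \ref{lem:heavy}.

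\subsection{Arcs with few crossings}

Let $x,x'\in X$ satisfy $I(x)\subsetneq I(x')$, and put $l=k(x')$. Applying \eqref{eq:adapt} at a point of $I(x)$, we find that $2^l\le x_1-x_1'\le6\cdot2^l$. The difference $\phi(x',y)-\phi(x,y)$ is an affine function of $y_1$ alone, with slope $-2(x_1-x_1')$. Its zero $s(x,x')$ is the abscissa at which the two parabolas cross. Thus, for all $y$,
\begin{equation}\label{eq:cross}
2\cdot2^l\,|y_1-s(x,x')|\le|\phi(x',y)-\phi(x,y)|\le12\cdot2^l\,|y_1-s(x,x')|.
\end{equation}
We record the crossings of longer arcs with the arc of $x$ in a finite measure on the line,
\[
\mu_x(A)=\int_{\{x'\in X:\ I(x')\supsetneq I(x),\ s(x,x')\in A\cap3I(x)\}}4^{-k(x')}\,w(x')\,dx',
\]
and we define the \emph{crossing density}
\[
D(x)=2^{-k(x)}\|\mu_x\|.
\]
For $b>x_2$ we also write $\sigma(x,b)=x_1+\sqrt{b-x_2}$.

\begin{lemma}\label{lem:cross}
Let $x\in X_{k,j}(y)$ and $J=[y_1-32\cdot2^j,\ y_1+32\cdot2^j]$. Then $J\subset3I(x)$, and:
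\begin{enumerate}
\item[(a)] $D(x)\le G_k(y)$;
\item[(b)] $\mu_x(J)\ge2^j\sum_{l>k}g_{l,j}(y)$;
\item[(c)] $y_2>x_2$ and $\sigma(x,y_2)\in J$.
\end{enumerate}
\end{lemma}

\begin{proof}
The inclusion holds because $y_1\in I(x)$ and $32\cdot2^j\le2^k/32$.

(a) Suppose that $x'$ contributes to $\mu_x$ and $k(x')=l$. Then $y_1\in I(x')$ and $|y_1-s(x,x')|\le2\cdot2^k$. By \eqref{eq:cross},
\[
|\phi(x',y)|\le24\cdot2^{l+k}+4^k/32\le32\cdot2^{l+k},
\]
so $x'\in X_{l,k}(y)$. Hence $D(x)\le\sum_{l>k}2^{-2l-k}w(X_{l,k}(y))=G_k(y)$.

(b) Let $l>k$ and $x'\in X_{l,j}(y)$. The dyadic intervals $I(x)$ and $I(x')$ both contain $y_1$, so $I(x)\subsetneq I(x')$. By \eqref{eq:cross},
\[
|y_1-s(x,x')|\le\frac{32\cdot2^j(2^l+2^k)}{2\cdot2^l}\le32\cdot2^j.
\]
Therefore $\mu_x(J)\ge\sum_{l>k}4^{-l}w(X_{l,j}(y))$, which is (b).

(c) We have $y_2-x_2=(y_1-x_1)^2+\phi(x,y)>0$, and
\[
|\sigma(x,y_2)-y_1|=\frac{|\phi(x,y)|}{\sqrt{y_2-x_2}+y_1-x_1}\le16\cdot2^j.\qedhere
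\]
\end{proof}

\begin{lemma}\label{lem:light}
For every Borel set $Z\subset X$ and every $t>0$,
\[
|\Omega(Z,t,3)|\le\frac C{t^2}\int_ZD\,w.
\]
\end{lemma}

\begin{proof}
Let $\Sigma_x=\{s\in3I(x):M\mu_x(s)>t/64\}$, so that $|\Sigma_x|\le128\cdot2^{k(x)}D(x)/t$. For $b\in\R$ define a measure on the line by
\[
\nu_b(A)=\int_{\{x\in Z:\ x_2<b,\ \sigma(x,b)\in A\cap\Sigma_x\}}4^{-k(x)}\,w(x)\,dx.
\]
The substitution $b=x_2+(s-x_1)^2$ and \eqref{eq:adapt} give
\begin{equation}\label{eq:nu}
\int_{\R}\|\nu_b\|\,db=\int_Z4^{-k(x)}\int_{\Sigma_x}2(s-x_1)\,ds\ w(x)\,dx\le\frac Ct\int_ZD\,w.
\end{equation}

Let $y\in\Omega(Z,t,3)$. Take $j$ as in \eqref{eq:Omega} and $J$ as in Lemma \ref{lem:cross}. Let $l_0>j$ be the largest index for which $\sum_{l\ge l_0}g^Z_{l,j}(y)>t$. Each term is at most $t$, so this sum is at most $2t$. Consequently
\[
\sum_{j<k<l_0}g^Z_{k,j}(y)>t.
\]
Suppose that $j<k<l_0$ and $x\in Z\cap X_{k,j}(y)$. Lemma \ref{lem:cross}(b) gives $\mu_x(J)>2^jt=|J|t/64$, and hence $J\subset\Sigma_x$. By Lemma \ref{lem:cross}(c), the vertex $x$ contributes to $\nu_{y_2}(J)$. It follows that
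\[
\nu_{y_2}(J)\ge2^j\sum_{j<k<l_0}g^Z_{k,j}(y)>2^jt,
\]
so $M\nu_{y_2}(y_1)>t/64$. The section of $\Omega(Z,t,3)$ at height $b$ therefore has length at most $128\|\nu_b\|/t$. We integrate in $b$ and use \eqref{eq:nu}.
\end{proof}

\subsection{A holomorphic truncation}

Fix a Borel set $Y\subset X$ and an index $j_0$. The latter serves only to regularize, and no constant will depend on it. For $Q=I\times I'\in\D_k$ put
\[
Y_Q=\{x\in Y:\ I(x)=I,\ |\phi(x,c_Q)|\le8\cdot4^k\},\qquad a_Q=\frac{w(Y_Q)}{|Q|}.
\]
Only finitely many $Y_Q$ are non-empty, and each $x$ belongs to at most $17$ of them. By \eqref{eq:adapt}, we have $|\phi(x,y)-\phi(x,c_Q)|\le\frac{13}2\,4^k$ if $I(x)=I$ and $y\in Q$. Thus
\begin{equation}\label{eq:YQ}
Y\cap X_{k,j}(y)\subset Y_Q\subset B(c_Q,7\cdot2^k)\qquad(y\in Q,\ j<k).
\end{equation}

Extend $\phi(x,\cdot)$ to $\mathbb C^2$ as a polynomial. Then
\begin{equation}\label{eq:Im}
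\Im\phi(x,y+i\eta)=\eta_2-2(y_1-x_1)\eta_1.
\end{equation}
For $x\in Y_Q$ this quantity is non-negative on
\[
\mathcal T_Q=\{y+i\eta:\ y_1\in3I,\ \ \eta_2\ge\tau2^k\eta_1\text{ for all }\tau\in[2,14]\}.
\]
Since $Y_Q$ is bounded, the functions
\[
F_Q(z)=2^{-k}\int_{Y_Q}\frac{i\,w(x)\,dx}{\phi(x,z)+i4^{j_0}},\qquad\Phi_Q=\frac{F_Q}{1+F_Q}
\]
are holomorphic in a neighborhood of $\mathcal T_Q$, and $\Re F_Q\ge0$ there. The identities
\[
\Re\Phi_Q=\frac{\Re F_Q+|F_Q|^2}{|1+F_Q|^2}=1-\Re\frac1{1+F_Q}
\]
show that on $\mathcal T_Q$
\begin{equation}\label{eq:Phi}
|\Phi_Q|\le\min\{1,|F_Q|\},\qquad|\Phi_Q|^2\le\Re\Phi_Q,\qquad\Re\Phi_Q\ge\tfrac12\min\{1,\Re F_Q\}.
\end{equation}

Fix a smooth function $0\le\varphi\le1$, equal to $1$ on $[-1,1]^2$ and supported in $(-\frac32,\frac32)^2$. Let $\varphi_Q$ be its transplant to $Q$, that is, $\varphi_Q(c_Q+(2^ky_1,4^ky_2))=\varphi(y)$. On $\R^2$ define
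\[
h_Q=\varphi_Q\Phi_Q,\qquad e_Q=h_Q-S_kh_Q.
\]
The function $h_Q$ is smooth, is supported in the interior of $3Q$, and has non-negative real part. The next lemma says that its high frequencies lie essentially in the $k$-th sector.

\begin{lemma}\label{lem:spectrum}
For every $Q\in\D_k$ and every $f\ge0$,
\[
\int\Re h_Q\le Ca_Q|Q|,\qquad\int|e_Q|\,f\le Ca_Q|Q|\inf_QM_Sf.
\]
\end{lemma}

\begin{proof}
Put $\Psi(z)=\Phi_Q(c_Q+(2^kz_1,4^kz_2))$ and $h=\varphi\Psi$. Let $v$ be either of the vectors $(-1,-1)$ and $(1,15)$. Both satisfy $v_2-\tau v_1\ge1$ for $2\le\tau\le14$. So \eqref{eq:Im} and \eqref{eq:Phi} give
\begin{equation}\label{eq:Psi}
|\Psi(y+isv)|\le\frac{2^{-k}w(Y_Q)}{4^ks}=\frac{a_Q}s\qquad(|y_1|\le3/2,\ s>0).
\end{equation}
The set where $v\cdot\xi\ge0$ for both vectors is the cone $\{\xi_2\le-\xi_1\le15\xi_2\}$. For $|\xi|\ge2$, the function $m$ equals $1$ on a conic neighborhood of this cone. By compactness of the unit circle, for each $\xi$ in the support of $1-m$ we can choose one of the two vectors so that
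\begin{equation}\label{eq:v}
v\cdot\xi\le C-c|\xi|.
\end{equation}

Fix such $\xi$ and $v$, and a multi-index $\beta$ with $|\beta|\le3$. For $0\le s\le1$ let
\[
\Theta(s)=\int y^\beta\varphi(y)\,\Psi(y+isv)\,e^{-i(y+isv)\cdot\xi}\,dy.
\]
The product of the last two factors is a holomorphic function of $y+isv$, so on it $\partial_s$ acts as $iv\cdot\nabla_y$. We integrate by parts, moving these derivatives onto $y^\beta\varphi$. By \eqref{eq:Psi} and \eqref{eq:v},
\[
|\Theta^{(n)}(s)|\le C\,\frac{a_Q}s\,e^{-cs|\xi|}\qquad(0\le n\le4,\ 0<s\le1).
\]
Taylor's formula at $s=1$ now yields
\[
|\partial^\beta\widehat h(\xi)|=|\Theta(0)|\le\sum_{n=0}^3|\Theta^{(n)}(1)|+\int_0^1s^3|\Theta^{(4)}(s)|\,ds\le\frac{Ca_Q}{(1+|\xi|)^3}.
\]
Taking $\xi=0$ and $\beta=0$ and rescaling, we obtain the first assertion. The same estimate shows that the derivatives of $(1-m)\widehat h$ up to order three have $L^1$ norms at most $Ca_Q$. Therefore
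\[
\big|e_Q\big(c_Q+(2^ky_1,4^ky_2)\big)\big|\le Ca_Q(1+|y|)^{-3}.
\]
The second assertion follows by summing over the rectangles $2^nQ$, $n\ge0$.
\end{proof}

\subsection{Arcs whose vertices have bounded density}

\begin{lemma}\label{lem:heavy}
There is an absolute constant $K_0\ge3$ with the following property. If $Y\subset X$ is a Borel set on which $\kappa\le t$, then for all $K\ge K_0$ and $q\ge1$,
\[
|\Omega(Y,t,K)|\le C_q\,K^{-q}\,\frac{w(Y)}t.
\]
\end{lemma}

\begin{proof}
Dividing $w$ by $t$, we may take $t=1$. It suffices to treat $q=2,4,8,\dots$. We keep the notation of the preceding subsection and put
\[
h_k=\sum_{Q\in\D_k}h_Q,\qquad U=\sum_k\Re h_k.
\]

\emph{Step 1: a Carleson condition.} Let $R\in\D_l$ and $Y^R=\bigcup_{Q\subset R}Y_Q$. By \eqref{eq:YQ}, the balls $B(x,2^{k(x)}/500)$ with $x\in Y^R$ lie in $B(c_R,9\cdot2^l)$. The Vitali covering lemma gives a disjoint subfamily, with centers $x^i$, such that the balls $B(x^i,2^{k(x^i)}/100)$ cover $Y^R$. Since $\kappa(x^i)\le1$,
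\[
\sum_{Q\subset R}a_Q|Q|\le17\,w(Y^R)\le17\sum_i8^{k(x^i)}\le C|R|.
\]
Let $f\ge0$. We apply this bound to the maximal rectangles among those with $a_Q>0$ and $\inf_Qf>\lambda$, and integrate in $\lambda$. The result is
\[
\sum_Qa_Q|Q|\inf_Qf\le C\int f.
\]
Together with Lemma \ref{lem:spectrum} and H\"older's inequality, this gives
\[
\int f\sum_Q|e_Q|\le C\Big(\sum_Qa_Q|Q|\Big)^{1/q}\Big(\sum_Qa_Q|Q|\inf_Q(M_Sf)^{q'}\Big)^{1/q'}\le C_q\,w(Y)^{1/q}\|f\|_{q'},
\]
where $q'=q/(q-1)$. By duality,
\begin{equation}\label{eq:err}
\Big\|\sum_Q|e_Q|\Big\|_q^q\le C_q\,w(Y).
\end{equation}

\emph{Step 2: the moments of $U$.} For fixed $k$ the supports of the $h_Q$ overlap at most nine times. By \eqref{eq:Phi}, $|h_Q|^2\le\Re h_Q$. Hence $\sum_k|h_k|^2\le9U$. We also have
\[
0\le U\le\Big|\sum_kS_kh_k\Big|+\sum_Q|e_Q|.
\]
Thus \eqref{eq:LP} and \eqref{eq:err} imply
\[
\int U^q\le C_q\Big(\int U^{q/2}+w(Y)\Big).
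\]
By Lemma \ref{lem:spectrum}, $\int U\le Cw(Y)$. Induction over $q=2,4,8,\dots$ gives
\begin{equation}\label{eq:U}
\int U^q\le C_q\,w(Y).
\end{equation}

\emph{Step 3: a pointwise bound.} Suppose that \eqref{eq:Omega} holds at $y$ with $t=1$ and some $j\ge j_0$. Let $k>j$, let $Q\in\D_k$ contain $y$, and put $z=(y_1-i2^j,y_2)\in\mathcal T_Q$. For $x\in X_{k,j}(y)$, the number
\[
\phi(x,z)+i4^{j_0}=\phi(x,y)+4^j+i\big(2^{j+1}(y_1-x_1)+4^{j_0}\big)
\]
has imaginary part at least $4\cdot2^{k+j}$ and modulus at most $46\cdot2^{k+j}$. All points of $Y_Q$ make a non-negative contribution to $\Re F_Q(z)$. So \eqref{eq:YQ} gives $\Re F_Q(z)\ge c\,g^Y_{k,j}(y)$. As $g^Y_{k,j}(y)\le1$, it follows from \eqref{eq:Phi} that
\begin{equation}\label{eq:lower}
g^Y_{k,j}(y)\le C\,\Re\Phi_Q(z).
\end{equation}

The function $\zeta\mapsto\Re\Phi_Q(y_1-\zeta,y_2)$ is harmonic near the closed half-disc $\{|\zeta|\le2^{k-1},\ \Im\zeta\ge0\}$, and it is at most $1$ there. At a point $s$ of the diameter it equals $\Re h_Q(y_1-s,y_2)$. By the maximum principle for bounded harmonic functions, it is majorized by the Poisson integral of
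\[
s\longmapsto\Re h_k(y_1-s,y_2)+2\chi_{\{|s|>2^{k-1}\}}.
\]
Indeed, the Poisson integral of the second term equals $1$ on the open semicircle. Evaluating at $\zeta=i2^j$, we get
\[
\Re\Phi_Q(z)\le\frac1\pi\int_{\R}\frac{2^j}{s^2+4^j}\,\Re h_k(y_1-s,y_2)\,ds+C2^{j-k}.
\]
The kernel does not depend on $k$. Summing over $k>j$ and using \eqref{eq:lower}, we conclude that
\[
K<\sum_{k>j}g^Y_{k,j}(y)\le C\big(M_1U(y)+1\big).
\]
If $K_0$ is large enough, this forces $M_1U(y)\ge cK$. By \eqref{eq:U}, the points that satisfy \eqref{eq:Omega} with some $j\ge j_0$ form a set of measure at most $C_qK^{-q}w(Y)$. These sets increase to $\Omega(Y,1,K)$ as $j_0\to-\infty$.
\end{proof}

\subsection{The covering lemma}\label{sub:cover}

The bound of Lemma \ref{lem:heavy} is not integrable in $t$ if $Y$ is kept fixed. We therefore let an arc take part only when $t$ is close to its crossing density, and we handle the remaining arcs by Lemma \ref{lem:light}.

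\begin{lemma}\label{lem:cover}
For all $K\ge2K_0$ and $q\ge1$,
\[
\int_{\R^2}(G-KW)_+\le C_q\,K^{-q}\,w(X).
\]
\end{lemma}

\begin{proof}
Let $n=q+2$. For $t>0$ put
\[
Y_t=\{x\in X:\ \kappa(x)\le t,\ K^{-n}t<D(x)\le Kt\},\qquad Z_t=\{x\in X:\ D(x)\le K^{-n}t\}.
\]
We claim that
\begin{equation}\label{eq:incl}
\{y:\ W(y)\le t<G(y)/K\}\subset\Omega(Y_t,t,K/2)\cup\Omega(Z_t,t,3).
\end{equation}
Let $y$ belong to the left side. Since $G_j=0$ for large $j$, there is a largest $j$ with $G_j(y)>Kt$. Let $k>j$ and $x\in X_{k,j}(y)$. Lemma \ref{lem:basic}(c) gives $\kappa(x)\le t$. Lemma \ref{lem:cross}(a) and the maximality of $j$ give $D(x)\le G_k(y)\le Kt$. Thus $x\in Y_t\cup Z_t$, and
\[
\sum_{k>j}g^{Y_t}_{k,j}(y)+\sum_{k>j}g^{Z_t}_{k,j}(y)=G_j(y)>Kt.
\]
One of the two sums exceeds $Kt/2\ge3t$. Moreover, $g_{k,j}(y)\le t$ for all $k>j$ by Lemma \ref{lem:basic}(b). This proves \eqref{eq:incl}.

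We integrate the measures of the sets in \eqref{eq:incl} over $t>0$. By Lemmas \ref{lem:heavy} and \ref{lem:light},
\[
\int\Big(\frac GK-W\Big)_+\le C_nK^{-n}\int_0^\infty w(Y_t)\,\frac{dt}t+C\int_0^\infty\Big(\int_{Z_t}D\,w\Big)\frac{dt}{t^2}.
\]
Points with $D(x)=0$ contribute to neither integral. If $D(x)>0$, then $x\in Y_t$ requires $D(x)/K\le t<K^nD(x)$, while $x\in Z_t$ means $t\ge K^nD(x)$. By Fubini's theorem, the right side is at most
\[
C_nK^{-n}(n+1)(\log K)\,w(X)+CK^{-n}w(X).
\]
Multiplying by $K$ and using $\log K\le K$ completes the proof.
\end{proof}

\subsection{A compressed family of parabolas}

For Theorem \ref{thm:one} we need parabolas that are spread out above one interval and occupy a very small set elsewhere. Translates of the parabola become lines under the map $y\mapsto(y_1,y_2-y_1^2)$. We can thus use a variant of the Perron tree, in the digit form found in \cite{Ke}; compare also the sets with prescribed projections in \cite{Fa}.

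\begin{lemma}\label{lem:tree}
Let $0<\eta\le1/4$, $R\ge3$ and $\varepsilon>0$. There are a bounded, compactly supported weight $v$ with $\int v=1$, a Borel set $Z$ with $|Z|<\varepsilon$, and functions $V',V''\ge0$ supported in $[1,3]\times[-2,11]$, such that:
\begin{enumerate}
\item[(a)] $V'\le2\eta^{-2}$ almost everywhere, $\int V'\ge1/2$, and $\int V''=3\eta$;
\item[(b)] $\int_{-3}^3v(y-\gamma(t))\,dt\ge V'(y)$ for all $y$;
\item[(c)] if $|y_1|\le R$ and $y\notin Z$, then $\int_{-r}^rv(y-\gamma(t))\,dt$ is at most $V'(y)+V''(y)$ for all $r>0$, and it vanishes for $r<1/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $n$ be a large integer, and put
\[
\alpha(s)=s-1,\qquad\beta(s)=\eta(2-s),\qquad b_i=\Big(1-\frac in\Big)\alpha+\frac in\,\beta.
\]
Consider the random affine function
\[
\ell(s)=\sum_{i=1}^n\omega_i2^{-i}b_i(s)+2^{-n}(a+a's),
\]
where $\omega_i\in\{0,1\}$ and $a,a'\in[0,1]$ are independent and uniformly distributed. Its slope $\ell'$ and its value $\ell(0)$ lie in $[-1,1]$. The graph of $s^2+\ell(s)$ is the parabola with vertex $x$, where $x_1=-\ell'/2$ and $x_2=\ell(0)-x_1^2$. This vertex has a bounded probability density $v$. We take $v$ to vanish outside the compact set of possible vertices, which lies in $[-\frac12,\frac12]\times[-2,2]$.

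Let $V(y)=\int_{\R}v(y-\gamma(t))\,dt$. For each $s$, the function $V(s,\cdot)$ is the probability density of $s^2+\ell(s)$. Let $V'$ be the restriction of $V$ to the strip $1+\eta\le y_1\le2-\eta$, and let $V''$ be its restriction to the rest of the strip $1\le y_1\le2+\eta$. In this larger strip only $t\in[\frac12,3]$ contributes to $V$. This gives the support condition, the two integrals in (a), property (b), and property (c) for $1\le y_1\le2+\eta$.

If $1+\eta\le s\le2-\eta$, then $\alpha(s)\ge\eta\ge\beta(s)\ge\eta^2$, and so $b_1(s)\ge\dots\ge b_n(s)\ge\eta^2$. If two digit sequences first differ at the place $i$, the corresponding sums differ by at least
\[
2^{-i}b_i(s)-\sum_{i<i'\le n}2^{-i'}b_{i'}(s)\ge2^{-n}\eta^2.
\]
Given the digits and $a'$, the value $\ell(s)$ is uniform on an interval of length $2^{-n}$. For fixed $a'$, at most $1+\eta^{-2}$ of these $2^n$ intervals overlap. Hence $V'\le2\eta^{-2}$ almost everywhere.

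Let $Z$ be the set of all possible points $(s,s^2+\ell(s))$ with $|s|\le R$ and $s\notin[1,2+\eta]$. Then (c) holds, and it remains to estimate $|Z|$. For such $s$, the numbers $\alpha(s)$ and $\beta(s)$ have opposite signs and $|\beta(s)|\ge\frac12\eta^2|\alpha(s)|$. Thus
\[
b_i(s)=\Big(\frac in-\theta\Big)\big(\beta(s)-\alpha(s)\big),\qquad\theta=\frac{|\alpha(s)|}{|\alpha(s)|+|\beta(s)|}\le1-\frac{\eta^2}3.
\]
Let $i_0=\lfloor n\theta\rfloor$. For $i>i_0$ we have $|b_i(s)|\le C_R(i-i_0)/n$. Once $\omega_1,\dots,\omega_{i_0}$ are fixed, $\ell(s)$ is therefore confined to an interval of length $C_R(2^{-i_0}/n+2^{-n})$. So the section of $Z$ above $s$ has measure at most $C_R(1/n+2^{-n\eta^2/3})$, and $|Z|<\varepsilon$ for large $n$.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:main}}

The second inequality in \eqref{eq:main} is Lemma \ref{lem:N}. For the first we may assume, by monotone convergence, that $w$ is bounded. We begin by showing that
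\begin{equation}\label{eq:rwt}
w\big(\{\M\chi_E>2\lambda\}\big)\le C_q\,\lambda^{-1-1/q}\int_E\N w
\end{equation}
for all Borel sets $E$, all $0<\lambda<1$ and all $q\ge1$.

Given $x$, consider the maximal dyadic intervals $[a,a+2^k)$ with $a-x_1\ge2\cdot2^k$. They partition $(x_1,\infty)$, and by maximality they are adapted to $x$. Those that meet $(x_1,x_1+r)$ are contained in $(x_1,x_1+2r)$. Hence
\[
\frac1r\int_0^r\chi_E(x+\gamma(t))\,dt\le2\sup\{A_I\chi_E(x):\ I\text{ adapted to }x\}.
\]
The operator $\N$ commutes with the reflection $x_1\mapsto-x_1$ and with the dilations $x\mapsto(2^ix_1,4^ix_2)$. The reflection takes care of negative $t$, and the dilations reduce each residue class of scales modulo $10$ to the class $10\Z$. So it suffices to estimate the $w$-measure of the set of points $x$ for which $A_I\chi_E(x)>\lambda$ for some adapted $I$ of length $2^k$, $k\in10\Z$.

Enumerate the dyadic intervals of these lengths. The set in question is then an increasing union of bounded Borel sets $X$, each carrying a selection with $A_{I(x)}\chi_E(x)>\lambda$ on $X$. For each of them, Lemmas \ref{lem:basic}(a) and \ref{lem:cover} give
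\[
\lambda\,w(X)\le\int_EG\le K\int_EW+C_qK^{-q}w(X).
\]
Choose $K=\max\{2K_0,(2C_q/\lambda)^{1/q}\}$. Since $w(X)<\infty$, the last term can be absorbed on the left, and \eqref{eq:rwt} follows.

Now fix $p>1$, and choose $q$ so that $p_0=1+1/q<p$. For $\lambda>0$ let $E_i(\lambda)=\{|f|>2^i\lambda\}$. Then $|f|\le\lambda+\sum_{i\ge0}2^i\lambda\chi_{E_i(\lambda)}$, and therefore
\[
\{\M f>3\lambda\}\subset\bigcup_{i\ge0}\big\{\M\chi_{E_i(\lambda)}>2^{-i}(i+1)^{-2}\big\}.
\]
We apply \eqref{eq:rwt}, multiply by $\lambda^{p-1}$ and integrate in $\lambda$. This gives
\[
\int(\M f)^pw\le C_p\sum_{i\ge0}2^{-i(p-p_0)}(i+1)^{2p_0}\int|f|^p\,\N w,
\]
and the series converges. \qed

\subsection{Proof of Corollary \ref{cor:A1}}

By Fubini's theorem, a set of planar measure zero meets almost every translate of the reflected parabola in a set of length zero. Thus $\Mt$ preserves inequalities that hold almost everywhere. Consequently $\Mt(\Mt w)\le[w]_{A_1(\gamma)}^2w$ almost everywhere, and Theorem \ref{thm:main} applies. \qed

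\subsection{Proof of Theorem \ref{thm:one}}

Apply Lemma \ref{lem:tree} with $\eta=N^{-1/3}$, $R=4\cdot2^N$, and a small $\varepsilon$ to be chosen last. Let $Q$ run over the rectangles of $\D_k$ contained in $[0,1)^2$, for all integers $-N<k\le0$. Then $\sum_Q|Q|=N$. If $Q\in\D_k$ has lower left corner $p_Q$, let $T_Q(y)=p_Q+(2^ky_1,4^ky_2)$. Write $v_Q=v\circ T_Q^{-1}$, and define $V_Q'$ and $V_Q''$ in the same way. We set
\[
w=\sum_Qv_Q,\qquad E=\big([0,4]\times[-2,12]\big)\setminus\bigcup_QT_Q(Z).
\]
Then $\int w=N$, and for $Q\in\D_k$,
\begin{equation}\label{eq:scale}
\int_{-r}^rv_Q(y-\gamma(t))\,dt=2^k\int_{-r/2^k}^{r/2^k}v\big(T_Q^{-1}y-\gamma(t)\big)\,dt.
\end{equation}

If $y\in E$, then Lemma \ref{lem:tree}(c) applies to every $T_Q^{-1}y$. For fixed $k$ the supports of the $V_Q'$ have bounded overlap. Hence, almost everywhere on $E$,
\[
\Mt w\le\sup_{r>0}\frac1{2r}\sum_{k:\,2^k\le2r}2^k\sum_{Q\in\D_k}(V_Q'+V_Q'')\le C\eta^{-2}+2\sum_QV_Q''.
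\]
It follows that
\[
\int_E\Mt w\le C\eta^{-2}+6\eta N\le CN^{2/3}.
\]

For the lower bound we use the radius $r=3\cdot2^k$ when integrating against $v_Q$, $Q\in\D_k$. By \eqref{eq:scale} and Lemma \ref{lem:tree}(b),
\[
\int(\M\chi_E)\,w\ge\frac16\sum_Q\int_EV_Q'.
\]
Each $V_Q'$ is supported in $[0,4]\times[-2,12]$, is at most $2\eta^{-2}$, and has integral at least $|Q|/2$. The set removed in the definition of $E$ has measure at most $N\varepsilon$, and the number of rectangles depends only on $N$. For $\varepsilon$ small enough, the right side is therefore at least $N/20$. Since $\M\chi_E\le1$ and $\int w=N$, we obtain
\[
w\big(\{\M\chi_E>1/40\}\big)\ge\frac N{20}-\frac N{40}=\frac N{40}.
\]
This proves the theorem. \qed

\subsection{Proof of Proposition \ref{prop:H}}

Let
\[
\rho(y)=1+|y_1|+|y_2|^{1/2},\qquad d(y)=1+\frac{|y_2-y_1^2|}{\rho(y)},\qquad u=\rho^{-2}d^{-1/4}.
\]
Note that $1\le d\le\rho$ and $u=\rho^{-7/4}(\rho+|y_2-y_1^2|)^{-1/4}$. If $P\not\equiv0$ is a polynomial of degree at most two and $J$ is an interval, then factoring $P$ and applying the Cauchy--Schwarz inequality gives
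\begin{equation}\label{eq:poly}
\frac1{|J|}\int_J|P|^{-1/4}\le C\Big(\sup_J|P|\Big)^{-1/4}.
\end{equation}

We first check that $u\in A_1(\gamma)$. Fix $y$, and write $\rho=\rho(y)$, $d=d(y)$, $z(s)=y-\gamma(s)$ and $P(s)=z_2(s)-z_1(s)^2$. The polynomial $P$ has leading coefficient $-2$, and $|\rho(z(s))-\rho|\le2|s|$. If $r\le\rho/4$, then \eqref{eq:poly} gives
\[
\frac1{2r}\int_{-r}^ru(z(s))\,ds\le C\rho^{-7/4}\min\{\rho^{-1/4},|P(0)|^{-1/4}\}\le Cu(y).
\]
For $r>\rho/4$ it is enough to prove that
\begin{equation}\label{eq:whole}
\int_{\R}u(z(s))\,ds\le C\rho^{-1}d^{-1/4}.
\end{equation}
For $R=1,2,4,\dots$ let $J_R=\{s:R\le\rho(z(s))<2R\}$. This set lies in $[y_1-2R,y_1+2R]$, and on it $u(z(s))\le R^{-7/4}|P(s)|^{-1/4}$. The supremum of $|P|$ over that interval is at least $cR^2$. By \eqref{eq:poly}, the integral over $J_R$ is at most $CR^{-5/4}$. The terms with $R\ge\rho/100$ thus contribute at most $C\rho^{-5/4}\le C\rho^{-1}d^{-1/4}$.

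Suppose that $R<\rho/100$ and $s\in J_R$. Then $0.49\rho\le|s|\le2\rho$, $|P(s)|\le4R^2$, and $|P'(s)|=2|z_1(s)-s|\ge\rho/2$. Taking $P$ as the variable of integration, we find that the integral over $J_R$ is at most $C\rho^{-1}R^{-1/4}$. Moreover, the identity $y_2-y_1^2=P(s)-2sz_1(s)$ shows that $d\le10R$ if $J_R$ is non-empty. Summing over $R\ge d/10$ proves \eqref{eq:whole}.

Now let $L$ be large and
\[
E_L=\{y:\ 10\le y_1\le L,\ |y_2-y_1^2|\le3y_1\}.
\]
If $x\in[0,1]^2$, then $x+\gamma(t)\in E_L$ for $10\le t\le L-1$, and $x+\gamma(t)\notin E_L$ for $t<9$. So $\mathcal H\chi_{E_L}\ge c\log L$ on the unit square, where $u\ge c$. On the other hand, $u\le y_1^{-2}$ gives $u(E_L)\le6\log L$. Letting $L\to\infty$ shows that $\mathcal H$ is unbounded on $L^p(u)$ for every $1<p<\infty$.

Finally, let $E_L'=E_L\cap\{y_1\ge L/2\}$. Then $\M\chi_{E_L'}\ge1/5$ on the unit square, whereas $\int_{E_L'}u^{1+\delta}\le C_\delta L^{-2\delta}\to0$. Hence $\M$ is unbounded on $L^p(u^{1+\delta})$. \qed

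\end{document}
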